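\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{H\"older metrics, Ricci lower bounds, and the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a H\"older continuous Riemannian metric $g$ on a closed manifold $M^m$. We show that $g$ has Ricci curvature at least $K$ in the synthetic sense if and only if it is a uniform limit of smooth metrics with Ricci curvature at least $K-o(1)$. The dimension and the H\"older exponent are arbitrary.
\end{abstract}

\tableofcontents

\section{Introduction}

A lower bound for the Ricci curvature survives uniform limits. Let $g$ be a continuous Riemannian metric on a closed manifold $M^m$. Suppose that for each $\epsilon>0$ there is a smooth metric $\tilde g$ satisfying
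\begin{align}
\begin{cases}
e^{-\epsilon}g\le \tilde g\le e^{\epsilon}g,\\
Rc(\tilde g)\ge (K-\epsilon)\tilde g.
\end{cases}
\label{eq:goal}
\end{align}
Then $(M,d_g,dv_g)$ is an $RCD(K,m)$ space, by the stability theorems of \cite{LV}, \cite{St} and \cite{GMS}. The smoothing problem asks for the converse: when is a space with a synthetic Ricci lower bound a non-collapsed limit of smooth manifolds with almost the same bound? For general spaces there are topological obstructions. For instance, the spherical suspension of $\R P^2$ is not such a limit, by the work of Simon \cite{Si12}. For a metric tensor on a smooth manifold this obstruction is absent, and the problem is an analytic one.

If $g$ is of class $C^1$, then mollification gives (\ref{eq:goal}); see Graf \cite{Gr} and Kunzinger-Oberguggenberger-Vickers \cite{KOV}. Perelman \cite{Pe} smoothed metrics of positive Ricci curvature glued along a hypersurface. For a general Lipschitz metric, mollification is only known to control the negative part of the curvature in $L^p$ for finite $p$ (cf.\ \cite{CGHKS}). Mondino-Ryborz \cite{MR} proved that the synthetic and distributional bounds agree for metrics in $C^0\cap W^{1,2}$, but their theorem does not produce smooth approximations with a point-wise bound.

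The Ricci flow is an effective smoothing tool for scalar curvature (cf.\ \cite{BG}, \cite{JSZ}) and for other curvature conditions that it preserves (cf.\ \cite{Si02}, \cite{BCRW}, \cite{Lee}). Non-negative Ricci curvature is such a condition in dimension three, but not in higher dimensions (cf.\ \cite{BW}, \cite{Max}). To our knowledge, for $m\ge4$ the smoothing problem was open even for Lipschitz metrics. We solve it for all H\"older metrics.

\begin{theorem}[\textbf{Main Theorem}]
Suppose $M^m$ is a closed manifold, $m\ge2$, and $K\in\R$. Suppose $g$ is a Riemannian metric on $M$ of class $C^\alpha$ for some $\alpha\in(0,1)$. Then the following properties are equivalent.
\begin{itemize}
\item[(a)] $(M,d_g,dv_g)$ is an $RCD(K,m)$ space.
\item[(b)] For each $\epsilon>0$, there is a smooth metric $\tilde g$ on $M$ satisfying (\ref{eq:goal}).
\end{itemize}
In particular, (b) holds if $g\in C^\alpha\cap W^{1,2}$ and $Rc\ge Kg$ in the sense of distributions.
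\label{thm:main}
\end{theorem}

Theorem \ref{thm:main} has the following consequence.

\begin{corollary}
If a H\"older metric $g$ satisfies (a), then $(M,d_g)$ is a non-collapsed Ricci limit space in the sense of Cheeger-Colding \cite{CC}. If $K\neq0$, the approximating metrics can be chosen with $Rc\ge K$. If $K>0$, then $M$ carries a smooth metric of positive Ricci curvature.
\label{cor:limit}
\end{corollary}

Our argument needs a power rate of continuity. We do not know whether Theorem \ref{thm:main} holds for metrics that are merely continuous.

The core of Theorem \ref{thm:main} is a statement about smooth metrics, which turns an integral Ricci lower bound into a point-wise one. Fix a smooth metric $\bar g$ on $M$ and a number $A\ge1$. For a small parameter $t>0$, we consider smooth metrics $g$ satisfying (cf.\ Definition \ref{def:neg})
\begin{align}
&g\ge A^{-1}\bar g,\qquad \|g\|_{C^\alpha(M,\bar g)}\le A, \label{eq:holder}\\
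&\int_M\{Rc-Kg\}_-\,dv\le t^m. \label{eq:deficit}
\end{align}
We call $(M,\bar g)$, $\alpha$, $A$ and $K$ the \emph{data}, and we write $\beta=\alpha/2$.

\begin{theorem}
There are positive constants $t_0$ and $C$, depending only on the data, with the following property. Suppose $t\in(0,t_0)$ and $g$ is a smooth metric satisfying (\ref{eq:holder}) and (\ref{eq:deficit}). Then there is a smooth metric $\tilde g$ such that
\begin{align}
|\tilde g-g|_g\le Ct^{\frac{\alpha}{16}},\qquad
Rc(\tilde g)\ge\big(K-Ct^{\frac{\alpha}{16}}\big)\tilde g,\qquad
|Rm(\tilde g)|\le \frac Ct.
\label{eq:quant}
\end{align}
\label{thm:quant}
\end{theorem}

By the compactness theorem of Anderson-Cheeger \cite{AC}, condition (\ref{eq:holder}) can be replaced by geometric conditions.

\begin{corollary}
For each $m$, $K$, $A$ and $\epsilon>0$, there are positive constants $\delta$ and $C$ with the following property. Suppose $(M^m,g)$ is a closed Riemannian manifold with $Rc\ge-A$, injectivity radius at least $A^{-1}$, volume at most $A$, and $\int_M\{Rc-Kg\}_-dv\le\delta$. Then there is a smooth metric $\tilde g$ satisfying (\ref{eq:goal}) and $|Rm(\tilde g)|\le C$.
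\label{cor:inj}
\end{corollary}

Some uniform regularity is necessary here. Aubry \cite{Au} constructed closed manifolds of fixed volume and of diameter greater than $2\pi$, on which $\{Rc-(m-1)g\}_-$ is arbitrarily small in $L^{m/2}$. By Myers' theorem, they admit no metric satisfying (\ref{eq:goal}) with $K=m-1$ and $\epsilon$ small.

Let us describe the proof of Theorem \ref{thm:quant}. We start from an idea of Ma-Wang \cite{MW}: an integral bound for the negative part of the curvature can be carried by the Ricci flow through the initial time interval, on which the curvature has no uniform bound. In \cite{MW}, which builds on \cite{Wa}, this is done for the scalar curvature, and the flow is then compared with that of a smooth limit metric. We need the whole Ricci tensor, and we have no smooth limit. This causes two difficulties.

\textbf{The first difficulty} is that the Ricci lower bound is lost along the flow $g(s)$. The H\"older condition gives $|Rm|\le Cs^{\beta-1}$, and the resulting bound for the loss at time $s$ is $Cs^{2\beta-1}$. This blows up as $s\to0$. Therefore we measure the loss point-wise against a solution of the heat equation, which is comparable to the scalar curvature where the latter is large. The use of a heat flow to dominate the negative part of the curvature goes back to Bamler, Cabezas-Rivas and Wilking \cite{BCRW}.

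\begin{theorem}
There are positive constants $T$, $C$ and $C_1$, depending only on the data, with the following property. Suppose $t\in(0,T/8]$ and $g$ satisfies (\ref{eq:holder}) and (\ref{eq:deficit}). Then the Ricci flow $g(s)$ with $g(0)=g$ exists on $[0,T]$. Furthermore, there is a solution $u\ge1$ of $\partial_su=\Delta_{g(s)}u$ such that on $M\times[t/4,T]$ we have
\begin{align}
&|Rc|\le Cu,\qquad u\le R+C,\qquad u\le Cs^{\beta-1}, \label{eq:u}\\
&N_s:=Rc-Kg(s)+C_1s^\beta u\,g(s)\ge0. \label{eq:N}
\end{align}
\label{thm:flow}
\end{theorem}

\textbf{The second difficulty} is to repair the loss in (\ref{eq:N}). We must raise every eigenvalue of $Rc$ by a small multiple of $R$. A conformal variation $\varphi g$ changes $Rc$, to first order, by $-\frac12(\Delta\varphi)g-\frac{m-2}{2}\nabla^2\varphi$. Such variations were used by Ehrlich \cite{Eh} to spread positive Ricci curvature. If $\varphi$ is a time integral of $R$, then the first term is what we need. However, the second term has the same size and has no sign. The key observation is that, by the contracted Bianchi identity, $R$ is almost constant in any direction in which the non-negative tensor $N_s$ is almost degenerate.

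\begin{theorem}
Under the conditions of Theorem \ref{thm:flow}, suppose $s\in[t,T/8]$, $x\in M$, and $\xi\in T_xM$ satisfies $|\xi|_{g(s)}\le2$. Put $U=u(x,4s)$. Then at $(x,s)$ we have
\begin{align}
&|\nabla^jRc|\le Cs^{-\frac j2}U,\qquad j=0,1,2, \label{eq:der}\\
&s\,|\nabla^2R(\xi,\xi)|\le C\sqrt{U\left(N_{2s}(\xi,\xi)+s^\beta U\right)}, \label{eq:hess}
\end{align}
where $C$ depends only on the data.
\label{thm:hess}
\end{theorem}

By (\ref{eq:hess}), the Hessian term matters only in directions where the Ricci curvature is already large. In those directions it can be compensated by a variation along the Ricci tensor itself. Accordingly, the metric in Theorem \ref{thm:quant} is
\begin{align}
\tilde g=g(t)+t^{\frac\beta2}\int_t^{t^{\beta/4}}\Big(\frac st\Big)^{\frac{\beta^2}{8}}\big\{\Lambda Rc(s)+R(s)g(s)\big\}\,ds,
\label{eq:formula}
\end{align}
where $\Lambda$ is a large constant depending only on the data.

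The paper is organized as follows. Section \ref{sec:pre} collects the estimates for the flow of a H\"older metric and the results that we quote. In Section \ref{sec:deficit} we prove Theorem \ref{thm:flow}, and in Section \ref{sec:hess} we prove Theorem \ref{thm:hess}. In Section \ref{sec:corr} we estimate the curvature of (\ref{eq:formula}) and obtain Theorem \ref{thm:quant}. Theorem \ref{thm:main} and the corollaries are proved in Section \ref{sec:main}.

\section{Preliminaries}
\label{sec:pre}

Unless stated otherwise, $C$ denotes a constant that depends only on the data and on the number of derivatives involved. It may change from line to line, but it never depends on $g$, $s$ or $t$. We write $X*Y$ for a linear combination of contractions of $X\otimes Y$.

\begin{definition}
For a smooth metric $g$, let $\zeta(x)$ be the lowest eigenvalue of $Rc-Kg$ at $x$. We set $\{Rc-Kg\}_-=\max\{0,-\zeta\}$.

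For a metric $g\in C^0\cap W^{1,2}$, the usual coordinate formula defines $R_{ij}$ as a distribution. We say that $Rc\ge Kg$ in the sense of distributions if, in each smooth chart, $(R_{ij}-Kg_{ij})X^iX^j\ge0$ for every smooth vector field $X$.
\label{def:neg}
\end{definition}

\begin{theorem}[Simon \cite{Si02}]
Suppose $\epsilon_0>0$ is sufficiently small, depending on $m$. Suppose $\hat g$ and $g$ are smooth metrics on $M$ with $(1+\epsilon_0)^{-1}\hat g\le g\le(1+\epsilon_0)\hat g$. Then the Ricci-DeTurck flow $G(s)$ with background $\hat g$ and $G(0)=g$ exists on an interval $[0,T]$, and
\begin{align}
(1+2\epsilon_0)^{-1}\hat g\le G(s)\le(1+2\epsilon_0)\hat g,\qquad |\hat\nabla^kG(s)|\le c_ks^{-\frac k2}.
\label{eq:simon}
\end{align}
Here $T$ and $c_k$ depend only on $m$, $\epsilon_0$, and bounds for the curvature of $\hat g$ and its derivatives.
\label{thm:simon}
\end{theorem}

For H\"older initial data these estimates improve by a power of $s$.

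\begin{lemma}
There is $T\in(0,1]$, depending only on the data, with the following property. If $g$ is smooth and satisfies (\ref{eq:holder}), then its Ricci flow exists on $[0,T]$, and
\begin{align}
|\nabla^kRm|\le Cs^{\beta-1-\frac k2},\qquad e^{-Cs^\beta}g\le g(s)\le e^{Cs^\beta}g.
\label{eq:decay}
\end{align}
\label{lem:decay}
\end{lemma}

\begin{proof}
Fix a small $\epsilon_0=\epsilon_0(m)$. By mollifying $g$ at a scale that depends only on the data, we obtain a background $\hat g$ to which Theorem \ref{thm:simon} applies with uniform constants.

Fix $x_0\in M$. Take normal coordinates for $\hat g$ at $x_0$, on a ball of uniform radius $r_0\le\frac12$ on which $|\hat g_{ij}-\delta_{ij}|\le\epsilon_0$. There the flow reads
\[
\partial_sG_{ij}=G^{ab}\partial_a\partial_bG_{ij}+Q_{ij},\qquad |Q|\le C(m)|\partial G|^2+C,
\]
where $Q$ is a polynomial of degree two in $\partial G$ whose coefficients are smooth in $(x,G)$. Put $V_{ij}=G_{ij}-g_{ij}(x_0)$. Then $|V|\le C(m)\epsilon_0$. Hence, for $\epsilon_0$ small,
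\[
(\partial_s-G^{ab}\partial_a\partial_b)|V|^2\le-|\partial G|^2+2|V||Q|\le C.
\]
Shrink $T$ so that $\rho=|x|^2+4ms\le1$ and $T\le r_0^2$. Since $\alpha<1$, we have
\[
(\partial_s-G^{ab}\partial_a\partial_b)\rho^\alpha\ge\alpha\rho^{\alpha-1}\Big(4m-2\sum_aG^{aa}\Big)\ge\alpha m.
\]
On the parabolic boundary, $|V|^2\le C\rho^\alpha$ by (\ref{eq:holder}). The maximum principle then gives $|V|^2\le C\rho^\alpha$ everywhere. In particular, $|V|\le Cs^\beta$ on $B_{\sqrt s}\times[s/2,s]$.

Rescale this cylinder to unit size. By (\ref{eq:simon}), $V$ solves a linear parabolic system with scalar principal part. Its coefficients are bounded in every $C^k$, and its inhomogeneous term is $O(s)$ in every $C^k$. Interior estimates yield $|\partial^kG|(x_0,s)\le Cs^{\beta-k/2}$ for $k\ge1$. As $g(s)$ is isometric to $G(s)$, the first inequality in (\ref{eq:decay}) follows. The second one follows by integrating $\partial_sg=-2Rc$.
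\end{proof}

We shall work in the following charts. For $x\in M$ and $s\in(0,T/8]$, identify $(T_xM,g(s))$ with $\R^m$, and set
\begin{align}
\Phi(y)=\exp^{g(s)}_x(\sqrt s\,y),\qquad g^\sharp(\tau)=s^{-1}\Phi^*g(s\tau),\qquad (y,\tau)\in B_4\times[\tfrac14,8].
\label{eq:chart}
\end{align}
By (\ref{eq:decay}), the curvature of the rescaled flow is $O(s^\beta)$, together with each of its derivatives. Shrink $T$ if necessary. The Jacobi equation at $\tau=1$, followed by integration in $\tau$, shows that $\Phi$ is a local diffeomorphism and that
\begin{align}
\|g^\sharp_{ij}-\delta_{ij}\|_{C^k(B_4\times[\frac14,8])}\le Cs^\beta.
\label{eq:flat}
\end{align}
Thus the parabolic Harnack inequality (cf.\ \cite{Li}) holds in these charts with a uniform constant. If $f\ge0$ solves $\partial_sf=\Delta f$ along the flow, then its pull-back satisfies
\begin{align}
\sup_{B_3\times[\frac13,2]}f\le C\inf_{B_3\times[3,8]}f.
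\label{eq:harnack}
\end{align}

The linearization of the Ricci tensor at a metric $g$ is
\begin{align}
\mathcal L_g(h)_{ij}=\tfrac12g^{ab}\left(\nabla_a\nabla_ih_{jb}+\nabla_a\nabla_jh_{ib}-\nabla_a\nabla_bh_{ij}-\nabla_i\nabla_jh_{ab}\right).
\label{eq:lin}
\end{align}
The connections of $g+h$ and $g$ differ by a tensor $B=(g+h)^{-1}*\nabla h$. Their Ricci tensors differ by $\nabla_aB^a_{ij}-\nabla_iB^a_{aj}+B*B$. Therefore, if $|h|\le\frac12$, then
\begin{align}
|Rc(g+h)-Rc(g)-\mathcal L_g(h)|\le C(m)\left(|h||\nabla^2h|+|\nabla h|^2\right).
\label{eq:rem}
\end{align}

The next two results are needed only in Section \ref{sec:main}. A continuous metric is, near each point, bi-Lipschitz to a flat one with constant arbitrarily close to $1$. Hence the Sobolev space, the energy and the Laplacian of $(M,d_g,dv_g)$ are the classical ones.

\begin{theorem}[Mondino-Ryborz \cite{MR}]
Suppose $g\in C^0\cap W^{1,2}$ is a Riemannian metric on a closed manifold $M^m$. Then $(M,d_g,dv_g)$ is an $RCD(K,m)$ space if and only if $Rc\ge Kg$ in the sense of distributions.
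\label{thm:MR}
\end{theorem}

\begin{lemma}[Savar\'e \cite{Sa}; Gigli \cite{Gi}, Section 3.3]
Suppose $f_1$ and $f_2$ are Lipschitz functions on a compact $RCD(K,m)$ space, with $\Delta f_1,\Delta f_2\in L^2$. Then $\langle\nabla f_1,\nabla f_2\rangle\in W^{1,2}$.
\label{lem:savare}
\end{lemma}

\section{Estimate of the Ricci deficit along the flow}
\label{sec:deficit}

In this section we propagate the integral condition (\ref{eq:deficit}). The argument relies on the fact that the curvature bound in (\ref{eq:decay}) is integrable in time.

\begin{proof}[Proof of Theorem \ref{thm:flow}]
The flow exists on $[0,T]$ by Lemma \ref{lem:decay}. For a symmetric two-tensor $X$, write
\[
(D_sX)_{ij}=\partial_sX_{ij}+R_i^aX_{aj}+R_j^aX_{ia},
\]
so that $D_sg=0$. The tensor $P=Rc-Kg(s)$ satisfies
\begin{align}
(D_s-\Delta)P_{ij}=2R_{iajb}R^{ab}.
\label{eq:P}
\end{align}
Let $u$ and $v$ solve the heat equation along the flow, with
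\[
u(\cdot,0)=\sqrt{1+|P|^2}\,(\cdot,0),\qquad v(\cdot,0)=\{Rc-Kg\}_-.
\]
Then $u\ge1$ and $v\ge0$. The rest of the proof consists of three steps.

\medskip\noindent
\textit{Step 1. On $M\times[t/4,T]$ we have $v\le Ct$.}

By (\ref{eq:decay}), we have $\frac{d}{ds}\int v\,dv_{g(s)}=-\int Rv\,dv_{g(s)}\le Cs^{\beta-1}\int v\,dv_{g(s)}$. So (\ref{eq:deficit}) gives $\int v\,dv_{g(s)}\le Ct^m$ for all $s\in[0,T]$.

Apply (\ref{eq:harnack}) with $s=t/4$. It bounds $v(x,t/4)$ by a multiple of the infimum of $v(\cdot,t)$ over $B_{g(t/4)}(x,\sqrt t)$. All the metrics are uniformly equivalent to $\bar g$, so this ball has volume at least $C^{-1}t^{m/2}$. Hence $v(\cdot,t/4)\le Ct^{m/2}\le Ct$. The maximum principle extends this bound to later times.

\medskip\noindent
\textit{Step 2. The inequalities (\ref{eq:u}) hold.}

Put $f=\sqrt{1+|P|^2}$. Since $|\nabla f|\le|\nabla P|$, it follows from (\ref{eq:P}) and (\ref{eq:decay}) that $(\partial_s-\Delta)f\le Cs^{\beta-1}f$. Therefore $f\le Cu$, and
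\begin{align}
|Rc|\le Cu\quad\text{on }M\times[0,T].
\label{eq:Rcu}
\end{align}
At time zero we have $|P|\le\operatorname{tr}P+2m\{Rc-Kg\}_-$. So the function $R-mK+1+2mv-u$ is initially non-negative. It is a supersolution of the heat equation, because $(\partial_s-\Delta)R=2|Rc|^2$. Hence it stays non-negative. By Step 1, we obtain $u\le R+C$ for $s\ge t/4$. Then (\ref{eq:decay}) gives $u\le Cs^{\beta-1}$.

\medskip\noindent
\textit{Step 3. The inequality (\ref{eq:N}) holds.}

By (\ref{eq:decay}) and (\ref{eq:Rcu}), the right side of (\ref{eq:P}) has norm at most $Cs^{\beta-1}u$. Thus, for a sufficiently large constant $C'$,
\[
(D_s-\Delta)\left\{P+(v+C's^\beta u)g\right\}\ge(C'\beta-C)s^{\beta-1}u\,g\ge0.
\]
The tensor in braces is non-negative at $s=0$. By Hamilton's maximum principle \cite{Ha}, it remains non-negative. For $s\ge t/4$, Step 1 gives $v\le Ct\le Cs^\beta u$. This proves (\ref{eq:N}).
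\end{proof}

\section{Estimate of the Hessian of scalar curvature}
\label{sec:hess}

If a non-negative matrix solution of the heat equation on $\R^m$ has a null vector at one point, then it annihilates that vector at all earlier times. We use a quantitative form of this fact, together with the Bianchi identity.

\begin{proof}[Proof of Theorem \ref{thm:hess}]
We work in the chart (\ref{eq:chart}) at $(x,s)$. Let $R_{ij}(y,\tau)$ be the components of $s^{-1}\Phi^*Rc(g(s\tau))$. Let $\Delta_0$ be the Euclidean Laplacian. We regard $\xi$ as a constant vector field.

\medskip\noindent
\textit{Step 1. The estimate (\ref{eq:der}) holds.}

By (\ref{eq:harnack}), we have $u\le CU$ on $B_3\times[\frac13,2]$. Then $|R_{ij}|\le CU$ there, by (\ref{eq:u}). The functions $R_{ij}$ solve the heat equation of the Lichnerowicz Laplacian of $g^\sharp$. This is a linear system with scalar principal part. By (\ref{eq:flat}), its coefficients differ from those of $\partial_\tau-\Delta_0$ by $O(s^\beta)$ in every $C^k$. Interior estimates give
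\begin{align}
|\partial^kR_{ij}|\le CU\quad\text{on }\Omega:=B_2\times[\tfrac12,2],\qquad 0\le k\le3.
\label{eq:int}
\end{align}
Scaling back, we obtain (\ref{eq:der}).

\medskip\noindent
\textit{Step 2. Construction of a non-negative approximate solution of the heat equation.}

By (\ref{eq:N}), we can choose a constant $C_2$ such that
\[
Z_{ij}:=R_{ij}-Kg^\sharp_{ij}+C_2s^\beta U\delta_{ij}
\]
is a non-negative matrix on $\Omega$. Note that $U$ is a number and that $U\ge1$. It follows from (\ref{eq:flat}) and (\ref{eq:int}) that on $\Omega$ we have
\begin{align}
0\le Z\le CU,\qquad |(\partial_\tau-\Delta_0)Z|+|\partial(\partial_\tau-\Delta_0)Z|\le Cs^\beta U.
\label{eq:Z}
\end{align}

\medskip\noindent
\textit{Step 3. Put $q=N_{2s}(\xi,\xi)+s^\beta U$. For each coordinate vector $e_j$, we have}
\begin{align}
|\partial^2Z(\xi,e_j)|(0,1)\le C\sqrt{qU}.
\label{eq:row}
\end{align}

Let $z$ solve $\partial_\tau z=\Delta_0z$ on $\Omega$, with $z=Z(\xi,\xi)$ on the parabolic boundary. By (\ref{eq:Z}), we have $z\ge0$ and $|z-Z(\xi,\xi)|\le Cs^\beta U$. The definitions of $Z$ and $N_{2s}$ show that $z(0,2)\le Cq$. The Harnack inequality for $z$ then gives
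\[
Z(\xi,\xi)\le Cq\quad\text{on }B_1\times[\tfrac34,1].\]
Since $Z$ is non-negative, the Cauchy-Schwarz inequality yields
\[
|Z(\xi,e_j)|\le\sqrt{Z(\xi,\xi)Z(e_j,e_j)}\le C\sqrt{qU}\quad\text{on }B_1\times[\tfrac34,1].
\]
We also have $s^\beta U\le\sqrt{qU}$. So (\ref{eq:row}) follows from (\ref{eq:Z}) and the interior estimate for the scalar function $Z(\xi,e_j)$.

\medskip\noindent
\textit{Step 4. The estimate (\ref{eq:hess}) holds.}

Differentiating the contracted Bianchi identity, we have $\nabla_l\nabla_iR=2g^{jk}\nabla_l\nabla_kR_{ij}$. Contract this with $\xi^l\xi^i$. By (\ref{eq:flat}) and (\ref{eq:int}), we obtain
\[
s\,\nabla^2R(\xi,\xi)(x,s)=2\sum_j\partial_\xi\partial_jZ(\xi,e_j)(0,1)+O(s^\beta U).
\]
Now (\ref{eq:hess}) follows from (\ref{eq:row}).
\end{proof}

\section{Correction of the flow}
\label{sec:corr}

In this section we show that the metric (\ref{eq:formula}) has the required Ricci lower bound. The weight in (\ref{eq:formula}) increases with $s$, and this produces a positive term after integration by parts. Its growth is slow enough for this term to dominate all the nonlinear errors.

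\begin{proof}[Proof of Theorem \ref{thm:quant}]
Define
\[
\gamma=\frac{\beta^2}{8},\qquad t_1=t^{\frac\beta4},\qquad w(s)=t^{\frac\beta2}\Big(\frac st\Big)^\gamma,\qquad W=w(t_1),\qquad E=Wt_1^{\beta-1}.
\]
Throughout the proof, $t$ is sufficiently small depending on the data. In particular, $8t\le t_1\le T/8$. We have
\begin{align}
W\le E\le t^{\frac\beta4-\gamma}\le t^{\frac\beta8}.
\label{eq:E}
\end{align}

Fix $x\in M$ and $\xi\in T_xM$ with $|\xi|_{g(t)}=1$. Every quantity below is evaluated at $x$. We write $u(s)=u(x,s)$ and $U(s)=u(x,4s)$. By (\ref{eq:decay}), we may assume that $0.9\le|\xi|^2_{g(s)}\le1.1$ for $s\in[t,t_1]$.

By (\ref{eq:hess}) and Young's inequality, there is a constant $\Lambda>0$, depending only on the data, such that
\[
(m-2)s\,|\nabla^2R(\xi,\xi)|\le\frac\gamma8U+\gamma\Lambda\left(N_{2s}(\xi,\xi)+s^\beta U\right).
\]
We fix this $\Lambda$ and require $\Lambda t_1^\beta\le\frac18$. Then
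\begin{align}
(m-2)s\,|\nabla^2R(\xi,\xi)|\le\frac\gamma4U+\gamma\Lambda N_{2s}(\xi,\xi),\qquad s\in[t,t_1].
\label{eq:young}
\end{align}
As in (\ref{eq:formula}), we set
\[
k_s=\Lambda Rc(s)+R(s)g(s),\qquad h=\int_t^{t_1}w(s)k_s\,ds,\qquad \tilde g=g(t)+h.
\]
We shall compare all terms with the non-negative quantities
\[
I=\int_t^{t_1}wu\,\frac{ds}{s},\qquad J=\int_t^{t_1}wN_s(\xi,\xi)\,\frac{ds}{s},\qquad S=\int_t^{t_1}U\,\frac{ds}{s}.
\]

\medskip\noindent
\textit{Step 1. There hold}
\begin{align}
&\int_t^{t_1}wU\,\frac{ds}{s}\le I+CE,\qquad \int_t^{t_1}wN_{2s}(\xi,\xi)\,\frac{ds}{s}\le J+CE, \label{eq:shift}\\
&Wt_1^\beta S\le t^\gamma(I+CE), \label{eq:small}\\
&t^\beta u(t)\le Ct^{\frac\beta2}I. \label{eq:loss}
\end{align}

For (\ref{eq:shift}), substitute $\sigma=4s$ and $\sigma=2s$ respectively, and use that $w$ is increasing. By (\ref{eq:u}), both $u(\sigma)$ and $N_\sigma(\xi,\xi)$ are at most $C\sigma^{\beta-1}$. So the range $\sigma\ge t_1$ contributes at most $CE$.

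Next, we have $W\le t^{-\gamma}w(s)$ on $[t,t_1]$, and $t_1^\beta=t^{2\gamma}$. Thus (\ref{eq:small}) follows from (\ref{eq:shift}).

Finally, (\ref{eq:harnack}) gives $u(t)\le Cu(s)$ for $s\in[3t,8t]$. Hence $t^{\beta/2}u(t)\le CI$, which is (\ref{eq:loss}).

\medskip\noindent
\textit{Step 2. Let $\nabla^s$ be the connection of $g(s)$. For $s\in[t,t_1]$, there hold}
\begin{align}
&|\nabla^t\nabla^tk_s-\nabla^s\nabla^sk_s|\le CSU(s), \label{eq:conn}\\
&|h|\le CWt_1^\beta,\qquad |\nabla^th|^2\le CW^2t_1^\beta S,\qquad |\nabla^t\nabla^th|\le CWS. \label{eq:h}
\end{align}

Put $a=\int_t^{t_1}s^{-1/2}U\,ds$. By (\ref{eq:u}) and the Cauchy-Schwarz inequality,
\begin{align}
\int_t^{t_1}U\,ds\le Ct_1^\beta,\qquad a^2\le Ct_1^\beta S.
\label{eq:a}
\end{align}
The tensor $\Gamma=\nabla^s-\nabla^t$ vanishes at $s=t$ and satisfies $\partial_s\Gamma=g(s)^{-1}*\nabla^sRc$. Therefore (\ref{eq:der}) gives
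\[
|\Gamma|\le C\int_t^s\sigma^{-\frac12}U(\sigma)\,d\sigma\le C\min\{a,\sqrt s\,S\}.
\]
Moreover, $\partial_s\nabla^t\Gamma=\nabla^s\partial_s\Gamma+\Gamma*\partial_s\Gamma$. Integrating this, we obtain
\[
|\nabla^t\Gamma|\le C(S+a^2)\le CS.
\]
Now we have
\begin{align*}
\nabla^tk_s&=\nabla^sk_s+\Gamma*k_s,\\
\nabla^t\nabla^tk_s&=\nabla^s\nabla^sk_s+\Gamma*\nabla^sk_s+\nabla^t\Gamma*k_s+\Gamma*\Gamma*k_s.
\end{align*}
By (\ref{eq:der}), $|(\nabla^s)^jk_s|\le Cs^{-j/2}U$ for $j\le2$. This proves (\ref{eq:conn}). It also shows that
\[
|\nabla^tk_s|\le C(s^{-\frac12}+a)U,\qquad |\nabla^t\nabla^tk_s|\le C(s^{-1}+S)U.
\]
Multiplying by $w\le W$, integrating, and using (\ref{eq:a}), we arrive at (\ref{eq:h}).

\medskip\noindent
\textit{Step 3. There holds}
\begin{align}
2Rc(\tilde g)-2Rc(g(t))={}&w(t)k_t-Wk_{t_1}+\gamma\int_t^{t_1}wk_s\,\frac{ds}{s}\notag\\
&-(m-2)\int_t^{t_1}w\,\nabla^s\nabla^sR(s)\,ds+O(Wt_1^\beta S).
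\label{eq:expand}
\end{align}

By (\ref{eq:E}) and (\ref{eq:h}), the tensor $h$ is small. So $\tilde g$ is a metric, and (\ref{eq:rem}) gives
\[
Rc(\tilde g)-Rc(g(t))=\int_t^{t_1}w\,\mathcal L_{g(t)}(k_s)\,ds+O(Wt_1^\beta S).
\]
It follows from (\ref{eq:lin}), (\ref{eq:conn}) and (\ref{eq:decay}) that
\[
|\mathcal L_{g(t)}(k_s)-\mathcal L_{g(s)}(k_s)|\le CSU+Cs^{\beta-1}U.
\]
We compute $\mathcal L_{g(s)}(k_s)$. The equation $\partial_sg=-2Rc$ implies $2\mathcal L_{g(s)}(Rc)=-\partial_sRc$. Also, (\ref{eq:lin}) and the evolution equation of $R$ give
\begin{align*}
2\mathcal L_{g(s)}(Rg)&=-(\Delta R)g-(m-2)\nabla^2R\\
&=-\partial_s(Rg)-(m-2)\nabla^2R+2|Rc|^2g-2R\,Rc.
\end{align*}
The last two terms are bounded by $Cs^{\beta-1}U$. Consequently,
\[
2\mathcal L_{g(t)}(k_s)=-\partial_sk_s-(m-2)\nabla^s\nabla^sR+O(SU+s^{\beta-1}U).
\]
Multiply by $w$ and integrate over $[t,t_1]$. By (\ref{eq:a}), the error contributes $O(Wt_1^\beta S)$. Since $w'=\gamma w/s$, integration by parts gives (\ref{eq:expand}).

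\medskip\noindent
\textit{Step 4. The estimates (\ref{eq:quant}) hold.}

By the definition of $N_s$, we have
\[
k_s=\Lambda N_s+\left(R+\Lambda K-\Lambda C_1s^\beta u\right)g(s).
\]
Recall from (\ref{eq:u}) that $R\ge u-C$. As $t_1$ is small, it follows that
\[
k_s(\xi,\xi)\ge\Lambda N_s(\xi,\xi)+\tfrac12u-C.
\]
In particular, $w(t)k_t(\xi,\xi)\ge-CE$. Since $\gamma\int_t^{t_1}w\,\frac{ds}{s}\le W\le E$, we also obtain
\[
\gamma\int_t^{t_1}wk_s(\xi,\xi)\,\frac{ds}{s}\ge\gamma\Lambda J+\frac\gamma2I-CE.
\]
On the other hand, $W|k_{t_1}|\le CE$, while (\ref{eq:young}) and (\ref{eq:shift}) give
\[
(m-2)\int_t^{t_1}w\,|\nabla^2R(\xi,\xi)|\,ds\le\gamma\Lambda J+\frac\gamma4I+CE.
\]
Insert these inequalities and (\ref{eq:small}) into (\ref{eq:expand}). The terms containing $J$ cancel, and we find
\[
Rc(\tilde g)(\xi,\xi)\ge Rc(g(t))(\xi,\xi)+\Big(\frac\gamma8-Ct^\gamma\Big)I-CE.
\]
By (\ref{eq:N}) and (\ref{eq:loss}), we have $Rc(g(t))(\xi,\xi)\ge K-Ct^{\beta/2}I$. Thus the total coefficient of $I$ is positive for small $t$, and
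\[
Rc(\tilde g)(\xi,\xi)\ge K-CE.
\]
As $x$ and $\xi$ were arbitrary, $Rc(\tilde g)\ge(K-CE)g(t)$.

Furthermore, $|h|\le CE$ and $|g(t)-g|\le Ct^\beta$. In view of (\ref{eq:E}), this proves the first two inequalities in (\ref{eq:quant}). Finally, $S\le Ct^{\beta-1}$ by (\ref{eq:u}). So (\ref{eq:decay}) and (\ref{eq:h}) give $|Rm(\tilde g)|\le Ct^{\beta-1}$, which implies the third one.
\end{proof}

\section{Proof of the main theorem}
\label{sec:main}

It remains to approximate a H\"older metric by smooth metrics satisfying (\ref{eq:holder}) and (\ref{eq:deficit}). We first treat metrics in $W^{1,2}$, by a standard commutator argument.

\begin{lemma}
Suppose $g\in C^\alpha\cap W^{1,2}$ and $Rc\ge Kg$ in the sense of distributions. Then there are smooth metrics $g_\rho$, bounded in $C^\alpha$, such that $g_\rho\to g$ uniformly and $\int_M\{Rc(g_\rho)-Kg_\rho\}_-\,dv_{g_\rho}\to0$ as $\rho\to0$.
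\label{lem:moll}
\end{lemma}

\begin{proof}
Take a finite atlas with a subordinate partition of unity $\{\chi_\nu\}$. Let $g^\nu_\rho$ be the convolution of $g$, in the $\nu$-th chart, with a standard non-negative mollifier $\phi_\rho$. In this proof, $*\,\phi_\rho$ denotes this convolution. Put $g_\rho=\sum_\nu\chi_\nu g^\nu_\rho$.

Near the support of $\chi_\nu$, the metrics $g^\nu_\rho$ are bounded in $C^\alpha$. They converge to $g$ uniformly and in $W^{1,2}$, and
\begin{align}
\|g^\nu_\rho-g\|_{L^2}=O(\rho),\qquad \|\partial^2g^\nu_\rho\|_{L^2}=o(\rho^{-1}).
\label{eq:moll}
\end{align}
These properties hold in any smooth chart, and $g_\rho$ has them as well.

In coordinates, $Rc=L(g^{-1},\partial^2g)+Q(g^{-1},\partial g)$. Here $L$ is bilinear, and $Q$ is a polynomial that is quadratic in $\partial g$. For each of our approximations, the term $Q$ converges in $L^1$ to $Q(g^{-1},\partial g)$. By (\ref{eq:moll}), replacing the first argument of $L$ by $g^{-1}$ causes an error that tends to zero in $L^1$.

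The commutator lemma of DiPerna-Lions (\cite{DL}, Lemma II.1) states that
\[
f_1\,\partial(f_2*\phi_\rho)-(f_1\,\partial f_2)*\phi_\rho\to0\quad\text{in }L^1_{loc}
\]
whenever $f_1\in W^{1,2}_{loc}$ and $f_2\in L^2_{loc}$. Apply it with $f_1$ a component of $g^{-1}$ and $f_2$ a component of $\partial g$. Then, near the support of $\chi_\nu$,
\[
\{Rc(g^\nu_\rho)-Kg^\nu_\rho\}-\{Rc(g)-Kg\}*\phi_\rho\to0\quad\text{in }L^1.
\]
By hypothesis, $\{Rc(g)-Kg\}*\phi_\rho$ is a non-negative matrix.

Finally, $\partial^2g_\rho-\sum_\nu\chi_\nu\partial^2g^\nu_\rho\to0$ in $L^2$, because $\sum_\nu\chi_\nu=1$ and $g^\nu_\rho\to g$ in $W^{1,2}$. Hence $Rc(g_\rho)-\sum_\nu\chi_\nu Rc(g^\nu_\rho)\to0$ in $L^1$. So $Rc(g_\rho)-Kg_\rho$ is the sum of a non-negative tensor and a tensor that tends to zero in $L^1$.
\end{proof}

A H\"older metric satisfying the synthetic bound need not lie in $W^{1,2}$, since that bound is invariant under $C^{1,\alpha}$ diffeomorphisms. The next lemma shows that a small diffeomorphism restores the Sobolev regularity.

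\begin{lemma}
Suppose $g\in C^\alpha$ and $(M,d_g,dv_g)$ is an $RCD(K,m)$ space. Then there are $C^{1,\alpha}$ diffeomorphisms $\Psi$ of $M$, arbitrarily close to the identity in $C^1$, such that $\Psi_*g\in C^\alpha\cap W^{1,2}$.
\label{lem:gauge}
\end{lemma}

\begin{proof}
Let $\mathcal A=\{f\in C^{1,\alpha}(M):\Delta_gf\in L^\infty\}$. We claim that $\mathcal A$ is dense in $C^1(M)$.

By Schauder theory, each point has a harmonic chart $y=(y^1,\dots,y^m)$ of class $C^{1,\alpha}$ (cf.\ \cite{Ta}). Let $\varphi$ be smooth and compactly supported in the image of this chart. Then
\[
\Delta_g(\varphi\circ y)=(\partial_a\partial_b\varphi)(y)\,\langle\nabla y^a,\nabla y^b\rangle,
\]
so $\varphi\circ y\in\mathcal A$. The claim follows by a partition of unity and mollification in these charts.

Embed $M$ smoothly in a Euclidean space, and let $\pi$ be the nearest point projection of a tubular neighborhood onto $M$. Approximate the inclusion in $C^1$ by a map $F$ whose components $F^a$ belong to $\mathcal A$. Then $\Psi=\pi\circ F$ is a $C^{1,\alpha}$ diffeomorphism close to the identity in $C^1$. In smooth coordinates $z^i$, the inverse of $\Psi_*g$ is given by
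\[
(\Psi_*g)^{ij}\circ\Psi=\partial_a(z^i\circ\pi)(F)\;\partial_b(z^j\circ\pi)(F)\;\langle\nabla F^a,\nabla F^b\rangle_g.
\]
By Lemma \ref{lem:savare}, the right side lies in $C^\alpha\cap W^{1,2}$. This class is preserved by composition with $\Psi^{-1}$ and by inversion of positive definite matrices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Uniform convergence of metrics implies measured Gromov-Hausdorff convergence. So (b) implies (a), by the stability of the $RCD$ condition.

Suppose that $g\in C^\alpha\cap W^{1,2}$ satisfies $Rc\ge Kg$ in the sense of distributions. For small $\rho$, the metrics $g_\rho$ of Lemma \ref{lem:moll} satisfy (\ref{eq:holder}) with one constant $A$. Given $\epsilon>0$, first choose $t\in(0,t_0)$ so that the quantity $Ct^{\alpha/16}$ in (\ref{eq:quant}) is much smaller than $\epsilon$. Then choose $\rho$ so small that $g_\rho$ satisfies (\ref{eq:deficit}) and $|g_\rho-g|_g$ is much smaller than $\epsilon$. Applying Theorem \ref{thm:quant} to $g_\rho$, we obtain a metric $\tilde g$ satisfying (\ref{eq:goal}).

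Now suppose only that $g\in C^\alpha$ satisfies (a). The metrics $\Psi_*g$ of Lemma \ref{lem:gauge} are isometric to $g$, so they satisfy (a). By Theorem \ref{thm:MR} and the previous paragraph, each of them satisfies (b). They converge uniformly to $g$ as $\Psi$ tends to the identity in $C^1$. Hence $g$ satisfies (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
The first assertion follows from (b), since the volumes converge. If $K\ne0$ and $\epsilon<|K|$, then the metric $\frac{K-\epsilon}{K}\tilde g$ satisfies $Rc\ge K$. This gives the other two assertions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inj}]
By \cite{AC}, the closed $m$-manifolds with $Rc\ge-A$, injectivity radius at least $A^{-1}$ and volume at most $A$ form a precompact family in the $C^{1/2}$ topology. Thus, up to diffeomorphism, each of them satisfies (\ref{eq:holder}) with $\alpha=\frac12$, with a uniform constant, and with one of finitely many backgrounds $(M,\bar g)$. Choose $t$ small in terms of $\epsilon$ and these data, put $\delta=t^m$, and apply Theorem \ref{thm:quant}.
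\end{proof}

\end{document}
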